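\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\mult}{mult}
\newcommand{\Knum}{\mathrm K_{\mathrm{num}}}
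\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bn}{\mathbf n}
\newcommand{\bb}{{\mathbf n_\bullet}}
\newcommand{\one}{\mathbf 1}

\title{The area bound for Donaldson--Thomas invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The area law for black hole entropy predicts that the Donaldson--Thomas invariants of a compact Calabi--Yau threefold grow at most like the exponential of the square of the charge.
We prove this bound for every projective Calabi--Yau threefold, every Bridgeland stability condition in the distinguished component, and every numerical class.
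The estimate is locally uniform in the stability condition and has an analogue on every smooth projective variety.
We also prove a B\'ezout inequality for Euler characteristics weighted by the Behrend function.
\end{abstract}

\maketitle

\section{Introduction}

By \cite{Li26,LLL+,Che26}, every smooth projective complex variety $X$ has a distinguished connected component $\Stab^\dagger(X)$ of Bridgeland stability conditions with respect to its numerical Grothendieck group $\Knum(X)$.
If $X$ is a Calabi--Yau threefold, the $\sigma$-semistable objects of class $\gamma$ are counted by the generalized Donaldson--Thomas invariant $\DT_\sigma(\gamma)\in\mathbb Q$ of \cite{JS12,KS08,PT19}.

These numbers are the indices of BPS black holes of charge $\gamma$, whose Bekenstein--Hawking entropy is homogeneous of degree two in $\gamma$.
They are therefore expected to grow like $\exp(c\|\gamma\|^2)$; see Pioline--Vandoren \cite{PV09}.
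Likewise, Kontsevich--Soibelman \cite[Section~3.9]{KS20} expect the simple exponential bounds of local geometries to fail in the compact case.
Asymptotics of rank one and curve-counting invariants have been studied numerically \cite{HKMT09,AKP26}, and invariants of higher rank sheaves are determined by those of rank one \cite{FT23,LLPZ26,Rek26}.
To our knowledge, however, no upper bound of any order, valid for all $\gamma$, has been proved for the quintic or for any other simply connected projective Calabi--Yau threefold.

Our main result is the predicted upper bound.

\begin{theoremA}[\textnormal{see Theorem~\ref{thm:area}}]
Let $X$ be a smooth projective complex Calabi--Yau threefold, and let $K\subset\Stab^\dagger(X)$ be compact.
There is a constant $C$ such that
\[
|\DT_\sigma(\gamma)|\leq\exp\bigl(C\,|Z_\sigma(\gamma)|^2\bigr)
\]
for all $\sigma\in K$ and all nonzero $\gamma\in\Knum(X)$.
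\end{theoremA}

\noindent
The class need not be primitive and $\sigma$ may lie on walls.
The same estimate holds on every smooth projective variety, with or without the Behrend weight.
Denef--Moore \cite{DM11} found two-centered black holes whose entropy is cubic in the charge when the volume is allowed to grow with it.
Theorem~A shows that the index never has such growth on a compact set of stability conditions.
We do not prove a matching lower bound, and we do not identify the optimal constant.

Define the BPS invariants by $\DT_\sigma(\gamma)=\sum_{k\mid\gamma}k^{-2}\,\Omega_\sigma(\gamma/k)$.
The resummation of D-instantons proposed in \cite{PV09} presupposes that their growth is at most Gaussian, and this now follows.

\begin{corollaryB}[\textnormal{= Corollary~\ref{cor:gauss}}]
For $X$ and $K$ as in Theorem~A and $s\gg0$, the series
$\sum_{\gamma\neq0}|\Omega_\sigma(\gamma)|\,e^{-s|Z_\sigma(\gamma)|^2}$
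converges uniformly for $\sigma\in K$.
\end{corollaryB}

The Behrend function $\nu_U$ depends on the scheme structure of $U$, so it is not controlled by the usual bounds on Betti numbers.
We use the following substitute.

\begin{theoremC}[\textnormal{= Theorem~\ref{thm:bezout}}]
If $U\subset\mathbb A^n_\CC$ is the subscheme defined by $l$ polynomials of degree at most $D$, where $D\geq2$, then $\bigl|\int_U\nu_U\,d\chi\bigr|\leq(n+1)D^{n+2l}$.
\end{theoremC}

Theorem~A is reduced to Theorem~C as follows.
The mass-Hom bound of \cite{HLR,LLL+}, combined with Serre duality as in \cite{Che26}, bounds the cohomology of a semistable object linearly in its mass $m$.
We use this to describe the object by a bounded number of matrices of size $O(m)$ satisfying quadratic equations (Section~\ref{sec:models}).
Semistability is not given by equations of small degree, but we show that its indicator function is an Euler integral in $O(m^2)$ further variables (Section~\ref{sec:semistable}).
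Finally, we write $\DT_\sigma(\gamma)$ itself as a combination of such integrals (Section~\ref{sec:area}).

Several ingredients have well-known antecedents.
Truncated graded modules were used to construct moduli of sheaves in \cite{ACK07,BCHR14}.
A complexity theory for constructible functions was developed in \cite{Bas15}.
Lemma~\ref{lem:inversion} is a form of the inversion formula of Reineke \cite{Rei03} and Joyce \cite{Joy}, and the cancellation in Proposition~\ref{prop:formula} is the one behind Joyce's no-poles theorem \cite{Joy}; see also \cite{BR19}.

\section{The affine case}\label{sec:affine}

We work over $\CC$.
We write $\chi$ for the compactly supported Euler characteristic and $\int f\,d\chi$ for the Euler integral of a constructible function.
If $g\colon U'\to U$ is smooth of relative dimension $k$, then the Behrend functions satisfy $\nu_{U'}=(-1)^kg^*\nu_U$ \cite{Beh09}.

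\begin{theorem}\label{thm:bezout}
Let $U\subset\mathbb A^n$ be the closed subscheme defined by $l$ polynomials of degree at most $D$, where $D\geq2$.
Then
\[
\Bigl|\int_U\nu_U\,d\chi\Bigr|\leq(n+1)D^{n+2l}.
\]
\end{theorem}

The degree of a closed subset of affine space will mean the sum of the degrees of its irreducible components.
It is submultiplicative under intersections and does not increase on passing to the closure of a linear image \cite{Hei83}.
For $Z\subset\CC^n$ irreducible and closed, $N(Z)\subset T^*\CC^n$ denotes the conormal variety, which is irreducible of dimension $n$.

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
Let $f=(f_1,\dots,f_l)$ be the equations and let $\pi\colon\mathsf C\to U$ be the normal cone.
By definition \cite[Section~1]{Beh09},
\[
\nu_U=\sum_{\mathsf C'}(-1)^{\dim\pi(\mathsf C')}\mult(\mathsf C')\Eu_{\pi(\mathsf C')},
\]
where $\mathsf C'$ runs over the irreducible components of $\mathsf C$ and $\Eu$ is the local Euler obstruction.
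Fix $\mathsf C'$ and put $Z=\pi(\mathsf C')$.
By the main theorem of \cite{STV05}, $\int\Eu_Z\,d\chi$ is an alternating sum of $\dim Z+1$ numbers.
Each is the number of critical points of a general linear function $\lambda$ on $Z_{\mathrm{reg}}\cap L$, for a general affine subspace $L$ of some codimension.
Such a critical point gives an isolated point of $N(Z)\cap(L\times(\lambda+L^\perp))$.
Hence $|\int\Eu_Z\,d\chi|\leq(n+1)\deg N(Z)$, and it suffices to prove
\begin{equation}\label{eq:degrees}
\sum_{\mathsf C'}\mult(\mathsf C')\leq D^l,\qquad \deg N(Z)\leq D^{n+l}.
\end{equation}

Let $\mathsf D\subset\CC^n\times\CC^l\times\CC$ be the closure of $\{(x,y,t):f(x)=ty,\ t\neq0\}$.
It is a component of $\{f(x)=ty\}$, so $\deg\mathsf D\leq D^l$.
Its coordinate ring is the extended Rees algebra, so its scheme-theoretic fiber $\mathsf D_0$ over $t=0$ is $\mathsf C$.
B\'ezout's theorem gives the first inequality in \eqref{eq:degrees}.

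For $t\neq0$ the fiber $\mathsf D_t$ is smooth, with conormal covectors $(\xi,\eta)$ given by $t\xi+\sum_i\eta_i\,df_i(x)=0$.
Let $\mathsf N$ be the closure of the union over $t\neq 0$ of these conormal bundles.
It is irreducible of dimension $n+l+1$, and is a component of a set defined by $n+l$ equations of degree at most $D$.
Thus its fiber $\mathsf N_0$ has dimension at most $n+l$ and degree at most $D^{n+l}$.

We claim that $N(\mathsf C')\subset\mathsf N_0$; this is a case of the specialization of conormal varieties \cite{LT88}.
Let $p\in\mathsf C'$ be a smooth point of $\mathsf C_{\mathrm{red}}$, and let $u$ be a vector Hermitian-orthogonal to $T_p\mathsf C'$.
For small $s>0$, the point $p$ is the unique point of $\mathsf C$ nearest to $p+su$.
Choose nonzero $t_j\to0$ such that $p$ is a limit of points of $\mathsf D_{t_j}$, and let $p_j\in\mathsf D_{t_j}$ be nearest to $p+su$.
Every accumulation point of $(p_j)$ lies in $\mathsf C$ and is no farther from $p+su$ than $p$ is, so $p_j\to p$.
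The vectors $(p+su-p_j)/s$ are orthogonal to $\mathsf D_{t_j}$ at $p_j$ and converge to $u$.
This proves the claim.
By dimension, $N(\mathsf C')$ is a component of $\mathsf N_0$, so its degree is at most $D^{n+l}$.

Let $W\subset T^*\CC^n$ be the closure of the image of $N(\mathsf C')\cap\{\eta=0\}$ under the projection to $(x,\xi)$.
Then $\deg W\leq D^{n+l}$.
A covector conormal to $Z$ at a general point pulls back to a covector conormal to $\mathsf C'$, so $N(Z)\subset W$.
The form $\xi\,dx+\eta\,dy$ vanishes on the smooth locus of every subvariety of $N(\mathsf C')$.
Hence $\xi\,dx$ vanishes on the smooth locus of $W$, and $\dim W\leq n$.
Therefore $N(Z)$ is a component of $W$, which proves \eqref{eq:degrees}.
\end{proof}

We next introduce the functions that we can integrate against $\nu_U$.

\begin{definition}\label{def:cost}
A function $f\colon\CC^n\to\mathbb Q$ has \emph{cost at most $s$} if it is a finite sum
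\[
f(x)=\sum_ic_i\,\chi\bigl(\{y\in\CC^{b_i}:(x,y)\in V_i\}\bigr),\qquad b_i\leq s,\quad\sum_i|c_i|\leq2^s,
\]
where each $V_i\subset\CC^{n+b_i}$ is the zero set of polynomials of degree at most two.
\end{definition}

The following rules are immediate and will be used without comment.
Costs add under products.
Pullback by an affine-linear map does not increase the cost.
Integrating out $b$ variables adds at most $b$.
A linear combination whose coefficients have absolute sum at most $2^b$, with $b\geq0$, costs at most $b$ more than its most costly term.

\begin{lemma}\label{lem:rank}
Let $M_1(x),\dots,M_c(x)$ be matrices with at most $N$ columns whose entries are affine-linear in $x$.
The indicator function of any condition on their ranks has cost at most $3cN^2$.
\end{lemma}

\begin{proof}
For one matrix, put $\kappa(x)=\dim\ker M(x)$.
Then $\binom{\kappa}{k}$ is the Euler characteristic of the Grassmannian of $k$-planes in $\ker M(x)$.
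Each of the at most $\binom Nk$ ambient Schubert cells is an affine space of matrices $y$, of dimension at most $N^2$, in which this Grassmannian is given by $M(x)y=0$.
Since $\one_{\kappa=j}=\sum_k(-1)^{k-j}\binom kj\binom\kappa k$, the function $\one_{\kappa=j}$ has cost at most $2N^2$.
Now take products, and sum over at most $(N+1)^c$ tuples of ranks.
\end{proof}

\begin{lemma}\label{lem:slice}
Let a torus $T$ act diagonally on $\CC^b$.
Suppose that, for some basis $(e_\alpha)$ of its character lattice, every nonzero weight has the form $\pm e_\alpha$ or $e_\alpha-e_\beta$.
Then there is a subset $\Sigma\subset\CC^b$, with $\one_\Sigma$ of cost at most $2b$, such that $T\times\Sigma$ maps by a piecewise isomorphism onto the set of points with trivial stabilizer.
\end{lemma}

\begin{proof}
Stratify $\CC^b$ by the set of nonzero coordinates.
Their weights are the edges of a graph whose vertices are the indices $\alpha$ and one extra vertex.
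The stabilizer is trivial exactly when this graph is connected.
In that case the weights in a spanning tree form a basis of the character lattice, and we set the corresponding coordinates equal to $1$.
There are $2^b$ strata, and expanding the factors $1-\one_{z_i=0}$ gives at most $2^b$ terms for each.
\end{proof}

\begin{corollary}\label{cor:integral}
There is an absolute constant $C$ with the following property.
If $U\subset\mathbb A^n$ is defined by $l$ polynomials of degree at most two, $f$ has cost at most $s$, and $\mu$ is either $\nu_U$ or $1$, then
\[
\Bigl|\int_Uf\mu\,d\chi\Bigr|\leq e^{C(n+l+s+1)}.
\]
\end{corollary}

\begin{proof}
It suffices to bound $\int_{U'\cap V}\mu\,d\chi$, where $U'=U\times\mathbb A^b$ with $b\leq s$, and $V$ is a zero set of quadrics.
For $\mu=1$ this follows from Milnor's bound on Betti numbers \cite{Mil64}.
For $\mu=\nu_U$ we may replace $\mu$ by $\nu_{U'}$.
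The set $V$ is cut out by $n+b+1$ general linear combinations $g_j$ of its equations.
The scheme
\[
U''=\Bigl\{(z,y)\in U'\times\mathbb A^{n+b+1}:\sum\nolimits_jy_jg_j(z)=1\Bigr\}
\]
is an affine space bundle over $U'\setminus V$.
The integral in question is therefore $\int\nu_{U'}\,d\chi\pm\int\nu_{U''}\,d\chi$, and Theorem~\ref{thm:bezout} applies to both terms with $D=3$.
\end{proof}

\section{Finite models}\label{sec:models}

In this section $\iota\colon X\hookrightarrow\PP^r$ is a smooth projective variety of dimension $d$.
Let $S$ and $R$ be the homogeneous coordinate rings of $\PP^r$ and $X$.
For an integer $w\geq1$, put
\[
\cW=\{E\in\Db(X):H^j(X,E(i))=0\text{ for }|j|>w,\ 0\leq i\leq r\}.
\]
For $q\geq r$, let $\Lambda$ be the finite-dimensional algebra whose modules are the graded $R$-modules concentrated in degrees $0,\dots,q$, and let
\[
\Phi\colon\Db(X)\longrightarrow\Db(\Lambda),\qquad\Phi(E)=\bigoplus_{i=0}^q\mathrm R\Gamma(X,E(i)).
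\]
For a complex $M$ of graded modules, write $s_i(M)=(M\otimes_S^{\mathrm L}\CC)_i$.
This is the Koszul complex with terms $M_{i-p}\otimes\bigwedge^pS_1$, so for $i\leq q$ it is defined for $M\in\Db(\Lambda)$.

\begin{proposition}\label{prop:model}
Fix $w$.
For $q\gg0$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $E,E'\in\cW$, the map $\Hom(E,E'[j])\to\Hom(\Phi E,\Phi E'[j])$ is bijective for $j\leq2w+r+d$, and its source vanishes for $|j|>2w+r+d$.
\item An object $M\in\Db(\Lambda)$ lies in the essential image of $\cW$ if and only if $M_i$ has cohomology only in degrees $[-w,w]$ for $0\leq i\leq r$, and $s_i(M)$ is acyclic for $r<i\leq q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\rho\geq1$ bounding the internal degrees of $\Tor^S_*(R,\CC)$.
Let $\widetilde M$ be a bounded complex of finitely generated graded $R$-modules in nonnegative internal degrees.
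Put $s_i=s_i(\widetilde M)$ and $t_i=(\widetilde M\otimes^{\mathrm L}_R\CC)_i$.
Tensoring $\widetilde M$ over $R$ with the canonical filtration of $R\otimes_S^{\mathrm L}\CC$ gives triangles
\[
u_i\longrightarrow s_i\longrightarrow t_i,
\]
where $u_i$ is an iterated extension of complexes $t_{i-e}[p]$ with $1\leq e\leq\rho$ and $p\geq1$.
Suppose that $\widetilde M_i\in\mathrm D^{\leq w}$ for $i\leq r$ and that $s_i=0$ for $r<i\leq q'$.
Then $t_i\in\mathrm D^{\leq w}$ for $i\leq r$, and $t_i\simeq u_i[1]$ for $r<i\leq q'$.
By induction,
\begin{equation}\label{eq:rate}
t_i\in\mathrm D^{\leq w-2(i-r)/\rho}\qquad\text{for all }i\leq q'.
\end{equation}

Let $j^*$ denote truncation to internal degrees at most $q$.
Its derived left adjoint $j_!$ sends the projective module $R(-i)_{\leq q}$ to $R(-i)$.
The functor $\Gamma E=\bigoplus_{i\geq0}\mathrm R\Gamma(X,E(i))$ is the fully faithful right adjoint of sheafification on complexes in nonnegative internal degrees, and $\Phi=j^*\Gamma$.

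Let $E\in\cW$.
Exactness of the Koszul complex on $\PP^r$ gives $s_i(\Gamma E)=0$ for $i>r$, which proves necessity in (ii).
The minimal $S$-free resolution of $\Gamma E$ then has terms only in degrees $[-w-r,w]$.
So $\Gamma E$ and $E$ have cohomology only in this range, which gives the vanishing in (i).
The cone of $j_!j^*\Gamma E\to\Gamma E$ is the quotient of the minimal $R$-free resolution whose generators are the $t_i$ with $i>q$.
By \eqref{eq:rate} with $q'=\infty$, it lies in $\mathrm D^{\leq w-2(q-r)/\rho}$.
Since $\Hom(\Phi E,\Phi E'[j])=\Hom(j_!j^*\Gamma E,\Gamma E'[j])$, this proves (i) for $q\gg0$.

Now let $M$ satisfy the conditions in (ii), and take $\widetilde M=j_!M$.
Then $t_i=0$ for $i>q$, and \eqref{eq:rate} holds with $q'=q$.
For $i>q$ we obtain $s_i\simeq u_i\in\mathrm D^{\leq w+1-2(q-r)/\rho}$.
Let $F$ be the subcomplex of the minimal $S$-free resolution of $\widetilde M$ generated in internal degrees at most $r$.
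Its terms lie in degrees $[-w-r,w]$.
The quotient by $F$ is generated by the $s_i$ with $i>q$.
It therefore vanishes in internal degrees at most $q$, and lies in $\mathrm D^{\leq-w-r-2}$ for $q\gg0$.
Consequently the complex of $R$-modules $M'=\tau_{\geq-w-r}\widetilde M$ is quasi-isomorphic to $F$ over $S$, and $j^*M'\simeq M$.
Let $E$ be the sheafification of $M'$.
The map $M'\to\Gamma E$ is a quasi-isomorphism, because this can be checked over $S$ and holds for $S(-i)$ with $0\leq i\leq r$.
Thus $\Phi E\simeq M$ and $E\in\cW$.
\end{proof}

By a \emph{model} we mean one of the following triples $(\Lambda,\Phi,\cW)$.
The first is the one above, with $q$ as in Proposition~\ref{prop:model}.
The second is the tilting equivalence on $Y=(\PP^1)^r$ given by the line bundles $\cO(I)$, $I\subset\{1,\dots,r\}$, with $\cW=\Db(Y)$; here $\cO(I)$ has degree one on the factors in $I$ and degree zero on the others.
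In both cases $\Lambda$ is a directed algebra.
In particular it has finite global dimension, and its indecomposable projectives $P_i$ satisfy $\End(P_i)=\CC$.
Fix a model for the rest of the section.

A \emph{type} is a finitely supported family $\bn=(n_{ij})$ of nonnegative integers.
Put
\[
P_\bn=\bigoplus_{i,j}P_i[-j]\otimes\CC^{n_{ij}},\qquad|\bn|=\sum n_{ij},\qquad\bn!=\prod n_{ij}!.
\]
The graded space $\End^\bullet(P_\bn)$ has dimension at most $|\bn|^2\dim\Lambda$.
Let $U_\bn\subset\End^1(P_\bn)$ be the subscheme $x^2=0$, and write $P_x$ for the complex with differential $x$.
We call $x$ \emph{minimal} if it has no scalar components $P_i\to P_i$.
Every $M\in\Db(\Lambda)$ has a minimal representative, unique up to isomorphism of complexes.
We refer to its type as the type of $M$.
Its entries are the dimensions of the groups $\Ext^*(M,S_i)$ with $S_i$ simple, so
\begin{equation}\label{eq:size}
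|\bn|\leq C_\Lambda\dim H^*(M).
\end{equation}
We identify objects of $\cW$ with their images under $\Phi$.
A function on these objects is extended by zero to $\Db(\Lambda)$.
Its \emph{cost on $U_\bn$} is the cost of $x\mapsto f(P_x)$, extended by zero to $\End^1(P_\bn)$.

Let $\cA\subset\cW$ be the heart of a bounded t-structure.
A \emph{flag} in $E\in\cA$ is a chain $0=E_0\subsetneq\dots\subsetneq E_k=E$.
Its type is $\bb=(\bn_1,\dots,\bn_k)$, where $\bn_i$ is the type of $E_i/E_{i-1}$.
Filter $P=\bigoplus_iP_{\bn_i}$ by the partial sums $F_iP$, and write $F^0$ for the maps preserving the filtration.
Let $G_\bb$ be the group of units of $F^0\End^0(P)$.
Let $U_\bb$ be the set of differentials $y\in F^0\End^1(P)$ whose diagonal blocks $y_i$ are minimal and represent objects of $\cA$.

\begin{lemma}\label{lem:flags}
The $G_\bb$-orbits in $U_\bb$ correspond bijectively to the isomorphism classes of objects with a flag of type $\bb$.
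The stabilizer of $y$ surjects onto the automorphism group of the flagged object, and the kernel $N_y$ is unipotent of dimension
\[
e(\bb)=\sum_{p\geq1}(-1)^{p-1}\dim F^0\End^{-p}(P).
\]
\end{lemma}

\begin{proof}
Extensions of complexes of projectives are given by triangular differentials, and $\Phi$ is bijective on $\Hom$ and $\Ext^1$ between objects of $\cA$.
By induction on $k$, every $y$ defines a flagged object and every flagged object arises in this way.

Let $y,y'$ define flags $E_\bullet,E'_\bullet$, and put $\mathsf H=\Hom^\bullet(P_y,P_{y'})$.
Consider the injection of complexes
\[
\mathsf H/F^0\mathsf H\longrightarrow\bigoplus_i\Hom^\bullet(F_iP_y,\,P_{y'}/F_iP_{y'}).
\]
Its source, its cokernel and $F^0\mathsf H$ are iterated extensions of the complexes $\Hom^\bullet(P_{y_a},P_{y'_b})$, so they have no cohomology in negative degrees.
Hence $H^0(F^0\mathsf H)$ is the subspace of $\Hom(E,E')$ on which all the composites $E_i\to E'/E_i'$ vanish.
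This is the space of flag-preserving maps.
A filtered chain map inducing an isomorphism of flagged objects is a homotopy equivalence on each diagonal block, so it is invertible by minimality.
This gives the bijection and the surjectivity.

Finally, $N_y=1+B$, where $B\subset F^0\End^0(P)$ is the space of coboundaries.
The diagonal blocks of an element of $B$ have no scalar components, so that element is nilpotent.
The vanishing of negative cohomology gives $\dim B=e(\bb)$.
\end{proof}

Call a function on the nonzero objects of $\cA$ \emph{constructible} if it is supported on finitely many types and is constructible on each $U_\bn$.
The Hall product of such functions is
\[
(f_1*\dots*f_k)(E)=\int_{E_\bullet}\prod_if_i(E_i/E_{i-1})\,d\chi.
\]
As the next proof shows, the flags that contribute are the classes of a constructible equivalence relation on a constructible set.
They therefore form a constructible set, the integral makes sense, and the product is associative by Fubini's theorem; cf.\ \cite{Joy}.

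\begin{proposition}\label{prop:hall}
Suppose that the objects in the support of $f_i$ have types $\bn'$ with $|\bn'|\leq N_i$, concentrated in degrees $[-c,c]$.
Suppose also that $f_i$ has cost at most $s_i$ on $U_{\bn'}$ for each such type.
Then on every $U_\bn$ the product $f_1*\dots*f_k$ has cost at most
\[
\sum_is_i+C\Bigl(|\bn|+\sum_iN_i\Bigr)^2,
\]
where $C$ depends only on $\Lambda$ and $c$.
\end{proposition}

\begin{proof}
Fix $x\in U_\bn$ and a type $\bb$ of flags.
Consider the pairs $(y,u)$ with $y\in U_\bb$ and $u\colon P_y\to P_x$ a quasi-isomorphism.
Each pair defines a flag in $P_x$.
By Lemma~\ref{lem:flags}, the pairs defining the same flag as $(y,u)$ form the space $G_\bb\times^{N_y}(u+B')$, where $B'$ is the vector space of null-homotopic maps.
The diagonal torus $T\subset G_\bb$ acts freely on this space, since $N_y$ is unipotent.
The quotient has Euler characteristic
\[
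\chi(T\backslash G_\bb/N_y)=\chi(T\backslash G_\bb)=\bn_1!\cdots\bn_k!.
\]
The weights of $T$ on the matrix entries of $y$ and $u$ are as in Lemma~\ref{lem:slice}, which provides a slice $\Sigma$.
Therefore
\[
(f_1*\dots*f_k)(P_x)=\sum_\bb\frac1{\bn_1!\cdots\bn_k!}\int\one_\Sigma(y,u)\,\one_{y^2=0,\ xu=uy}\,\one_{\operatorname{cone}(u)\text{ acyclic}}\prod_if_i(y_i)\,d\chi.
\]
Here $u$ runs over all maps of degree zero, and $y$ over the linear space of filtered maps of degree one with minimal diagonal blocks.
Put $N=|\bn|+\sum_iN_i$.
There are $O(N^2)$ variables and $e^{O(N)}$ types $\bb$.
Acyclicity of the cone is a condition on the rank of one matrix of size $O(N)$.
The claim follows from Lemmas~\ref{lem:rank} and~\ref{lem:slice}.
\end{proof}

\section{The semistable locus}\label{sec:semistable}

Let $X$ be a smooth projective variety of dimension $d$.
We write $v(E)\in\Knum(X)$ for the class of $E$, and fix a norm with $\|\gamma\|\geq1$ for $\gamma\neq0$.
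A stability condition $\sigma=(Z_\sigma,\cP_\sigma)$ has a \emph{mass-Hom bound} if for every $A$ there is $C_A$ such that $\dim\Hom(A,E)\leq C_Am_\sigma(E)$ for all $E$, where $m_\sigma$ is the mass \cite{HLR}.
By \cite[Theorem~A]{Che26}, a numerical stability condition with a mass-Hom bound has the support property for $\Knum(X)$.
Let $\Stab(X)$ be the manifold of stability conditions with this support property.
Its topology is given by Bridgeland's metric, which controls the differences of the phases $\phi^\pm$ and the logarithms of the ratios of masses, and which is finite on each component \cite[Section~8]{Bri07}.
The component $\Stab^\dagger(X)$ is the one containing the stability conditions of \cite{Li26,LLL+}; it is independent of the polarization by \cite[Theorem~E]{Che26}.

We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item There are an embedding $\iota\colon X\hookrightarrow\PP^r$ and stability conditions $\sigma_0\in\Stab^\dagger(X)$ and $\tau\in\Stab(Y)$, where $Y=(\PP^1)^r$, such that
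\[
\cP_{\sigma_0}(\phi)=\{E:h^*\iota_*E\in\cP_\tau(\phi)\}
\]
for the quotient map $h\colon Y\to\PP^r$.
The component of $\tau$ contains a stability condition $\tau_0$ whose heart $\cB$ is the extension closure of the objects $\cO(I)[r-|I|]$ \cite[Section~5.1, Theorems~5.6 and~6.2]{LLL+}.
\item The stability conditions in the components of $\sigma_0$ and $\tau$ have mass-Hom bounds \cite[Remark~7.3, Theorem~7.5 and its proof]{LLL+}.
\item For such $\sigma$, the semistable objects of phase $\phi$ and class $\gamma$ form an open substack $\fM_\sigma(\phi,\gamma)$, of finite type, of the stack of objects without negative self-extensions \cite{HLR}; see \cite[Theorem~8.23]{LLL+}.
\end{enumerate}
Let $\delta^\sigma_{\phi,\gamma}$ be the indicator function of the $\sigma$-semistable objects of phase $\phi$ and class $\gamma\neq0$.

\begin{theorem}\label{thm:tame}
Let $K\subset\Stab^\dagger(X)$ be compact.
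There are a model for $\iota$, with $\cP_\sigma([-1,2])\subset\cW$ for all $\sigma\in K$, and a constant $C$, such that $\delta^\sigma_{\phi,\gamma}$ has cost at most
\[
C(|\bn|+\|\gamma\|)^2
\]
on $U_\bn$, for all $\sigma\in K$, $\phi\in(0,1]$, $\gamma\neq0$ and $\bn$.
\end{theorem}

We first prove two lemmas.
The first is the argument of \cite[Theorem~A]{Che26}, carried out over a compact set.

\begin{lemma}\label{lem:linear}
Let $K$ be a compact subset of one of the components in \textup{(F2)}, and let $A$ be an object.
There is $C$ such that, for $\sigma\in K$ and $E\in\cP_\sigma([-1,2])$, the groups $\Hom(A,E[j])$ vanish for $|j|>C$ and have total dimension at most $Cm_\sigma(E)$.
\end{lemma}

\begin{proof}
We give the proof on $X$; it is the same on $Y$.
If $\Hom(A,E[j])\neq0$, then $\phi^-_\sigma(A)\leq j+2$.
By Serre duality we also have $j-1\leq\phi_\sigma^+(A\otimes\omega_X)+d$.
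These phases are bounded on $K$, so only finitely many $j$ occur.
Apply the mass-Hom bound at one point of $K$ to the corresponding objects $A[-j]$, and use that masses are uniformly comparable on $K$.
\end{proof}

Choose $A_1,\dots,A_g$ whose Euler pairings $\chi(A_l,-)$ separate the points of $\Knum(X)_{\mathbb R}$.
Applying the lemma to the objects $\cO(-i)$, $0\leq i\leq r$, we find $w$ such that $\cW$ contains the $A_l$ and all the categories $\cP_\sigma([-1,2])$ with $\sigma\in K$.
Fix a model with this $w$.
Apply the lemma again to the $A_l$ and to the $\cO(-i)$, $0\leq i\leq q$, and use \eqref{eq:size}.
We find that a semistable object $E$ of phase in $[-1,2]$ has a type $\bn(E)$ concentrated in a fixed range of degrees, and that
\begin{equation}\label{eq:linear}
|\bn(E)|+\|v(E)\|\leq C|Z_\sigma(E)|\leq C'\|v(E)\|
\end{equation}
uniformly on $K$.
The same holds on $Y$ for the tilting model.

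We shall also use that, in a fixed lattice,
\begin{equation}\label{eq:count}
\#\Bigl\{(\beta_1,\dots,\beta_k):k\geq1,\ \beta_i\neq0,\ \sum\nolimits_i\|\beta_i\|\leq M\Bigr\}\leq e^{CM}.
\end{equation}
This holds as soon as $\sum_{\beta\neq0}e^{-C\|\beta\|}\leq\frac12$.

\begin{lemma}\label{lem:inversion}
Let $\cA\subset\cW$ be a heart and $\cQ\subset\cA$ an extension-closed subcategory.
Assume that the indicator function $a_\beta$ of the objects of $\cQ$ of class $\beta$ is constructible for each $\beta$.
Let $\ell,\theta$ be real linear forms on the lattice, and let $c>0$.
Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every nonzero $E\in\cQ$ satisfies $\ell(E)\geq c\|v(E)\|>0$.
\item There are subcategories $\cQ^+,\cQ^0,\cQ^-\subset\cQ$, on whose nonzero objects $\theta$ is respectively positive, zero and negative, such that each object of $\cQ$ has a unique filtration with successive factors in $\cQ^+,\cQ^0,\cQ^-$.
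\end{enumerate}
If $\theta(\gamma)=0$, then the indicator function of the objects of $\cQ^0$ of class $\gamma$ is
\begin{equation}\label{eq:inversion}
\sum_{k\geq1}(-1)^{k-1}\sum_{\substack{\beta_1+\dots+\beta_k=\gamma\\ \theta(\beta_1+\dots+\beta_j)>0\ (1\leq j<k)}}a_{\beta_1}*\dots*a_{\beta_k},
\end{equation}
and every nonzero term satisfies $\sum_i\|\beta_i\|\leq\ell(\gamma)/c$.
\end{lemma}

\begin{proof}
The last assertion follows from (i), and it allows us to complete the Hall algebra with respect to the grading.
Put $a=1+\sum_\beta a_\beta$, and define $a^+,a^0,a^-$ in the same way from the three subcategories.
By (ii), $a=a^+*a^0*a^-$.
In each degree $\beta\neq0$ at most one of $a^+_\beta,a^0_\beta,a^-_\beta$ is nonzero, so this identity also shows, by induction on $\ell(\beta)$, that they are constructible.

Let $b=1+\sum(-1)^ka_{\beta_1}*\dots*a_{\beta_k}$, summed over the nonempty sequences with $\theta>0$ on all partial sums.
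After cancellation,
\[
b*a=1+\sum(-1)^{k-1}a_{\beta_1}*\dots*a_{\beta_k},
\]
summed over the sequences with $\theta>0$ on all proper partial sums and $\theta\leq0$ on the total.
Now $b*a^+=(b*a)*(a^0*a^-)^{-1}$.
Apart from the unit, the left side is supported in degrees with $\theta>0$ and the right side in degrees with $\theta\leq0$.
So both sides equal $1$, and $b*a=a^0*a^-$.
Taking the part of degree $\gamma$ gives \eqref{eq:inversion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Enlarge $K$ so that it is connected and contains $\sigma_0$, and choose the model as above.
On $Y$ we use the tilting model and the image of a path from $\tau_0$ to $\tau$.
Call a stability condition \emph{tame} if it satisfies the bound of the theorem for some constant.
Shifting complexes does not change costs, so the bound then holds for all phases.

We first show that $\tau_0$ is tame.
An object lies in $\cB$ and has class $\beta=\sum_Im_I\,v(\cO(I)[r-|I|])$ exactly when its minimal representative consists of $m_I$ copies of $P_I$ in degree $|I|-r$, for each $I$.
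On $U_\bn$ this is a condition on the cohomology of the complexes formed by the scalar components of $x$.
It involves a bounded number of ranks, so by Lemma~\ref{lem:rank} the function $a_\beta$ has cost $O(|\bn|^2)$.
For $\phi\in(0,1]$, apply Lemma~\ref{lem:inversion} with $\cQ=\cB$, $\ell(\beta)=\sum_Im_I$, $\theta=\operatorname{Im}(e^{-i\pi\phi}Z_{\tau_0})$, and the filtration by phases greater than, equal to, and less than $\phi$.
Then \eqref{eq:inversion}, \eqref{eq:count} and Proposition~\ref{prop:hall} give the required bound.

Next, suppose that $\sigma$ is tame and that $\sigma'$ is a point of the compact set at distance less than $\frac18$ from $\sigma$.
We show that $\sigma'$ is tame, with a constant independent of $\sigma'$.
For $\phi\in(0,1]$, put
\[
\cA=\cP_\sigma((\phi-\tfrac12,\phi+\tfrac12]),\quad\cQ=\cP_\sigma([\phi-\tfrac14,\phi+\tfrac14]),\quad\ell=\operatorname{Re}(e^{-i\pi\phi}Z_\sigma),\quad\theta=\operatorname{Im}(e^{-i\pi\phi}Z_{\sigma'}).
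\]
For $E\in\cQ$ we have $\ell(E)\geq m_\sigma(E)/\sqrt2$, so \eqref{eq:linear} gives hypothesis (i) of Lemma~\ref{lem:inversion}, uniformly in $\phi$.
By uniqueness of Harder--Narasimhan filtrations, $a_\beta$ is the sum of the products $\delta^\sigma_{\phi_1,\gamma_1}*\dots*\delta^\sigma_{\phi_l,\gamma_l}$ with $\sum\gamma_i=\beta$ and decreasing phases in $[\phi-\frac14,\phi+\frac14]$.
In particular it is constructible.

Let $\cQ^+,\cQ^0,\cQ^-$ be the intersections of $\cQ$ with $\cP_{\sigma'}(>\phi)$, $\cP_{\sigma'}(\phi)$ and $\cP_{\sigma'}(<\phi)$.
Note that $\cQ^0=\cP_{\sigma'}(\phi)$.
The $\sigma'$-phases of objects of $\cQ$ are within $\frac38$ of $\phi$, so $\theta$ has the required signs.
For $E\in\cQ$, let $E'\to E\to E''$ be the triangle with $E'\in\cP_{\sigma'}(>\phi)$ and $E''\in\cP_{\sigma'}(\leq\phi)$.
Then $\phi_\sigma^-(E')>\phi-\frac18$ and $\phi^+_\sigma(E'')<\phi+\frac18$.
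Rotating the triangle gives
\[
\phi_\sigma^+(E')\leq\max\{\phi^+_\sigma(E),\phi_\sigma^+(E'')-1\}\leq\phi+\tfrac14,\qquad
\phi_\sigma^-(E'')\geq\min\{\phi^-_\sigma(E),\phi_\sigma^-(E')+1\}\geq\phi-\tfrac14.
\]
So $E',E''\in\cQ$.
The same argument separates $E''$ into its parts of $\sigma'$-phase $\phi$ and less than $\phi$.
Uniqueness of truncations gives hypothesis (ii).

Substituting the expression for $a_\beta$ in \eqref{eq:inversion}, we write $\delta^{\sigma'}_{\phi,\gamma}$ as a combination of products $\delta^\sigma_{\phi_1,\gamma_1}*\dots*\delta^\sigma_{\phi_l,\gamma_l}$ with $\sum_i\|\gamma_i\|\leq C\|\gamma\|$.
The classes determine the phases, and each coefficient is at most $2^l$ in absolute value.
By \eqref{eq:linear} and tameness of $\sigma$, Proposition~\ref{prop:hall} applies with $N_i=O(\|\gamma_i\|)$ and $s_i=O(\|\gamma_i\|^2)$.
Together with \eqref{eq:count}, it shows that $\sigma'$ is tame.
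By connectedness and compactness, one tame point thus makes the whole compact set tame with a single constant.
In particular, $\tau$ is tame.

It remains to show that $\sigma_0$ is tame.
The part of $\Phi E$ in internal degrees at most $r$, viewed over $S$, is Beilinson's description of $\iota_*E$.
Thus, writing $(\Lambda_Y,\Phi_Y)$ for the model on $Y$, we have $\Phi_Yh^*\iota_*\simeq F\Phi$ for a dg functor $F\colon\Db(\Lambda)\to\Db(\Lambda_Y)$.
Both algebras are directed, so $F$ is given by tensoring with a bounded complex of finite projective bimodules.
It therefore maps $U_\bn$, by an affine-linear map, to $U_{\bn'}$ for some type with $|\bn'|=O(|\bn|)$.
By (F1), for $\phi\in(0,1]$ and $x\in U_\bn$,
\[
\delta^{\sigma_0}_{\phi,\gamma}(P_x)=\one_{P_x\simeq\Phi E\text{ with }E\in\cW,\ v(E)=\gamma}\cdot\delta^\tau_{\phi,h^*\iota_*\gamma}(FP_x).
\]
The second factor has cost $O((|\bn|+\|\gamma\|)^2)$.
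By Proposition~\ref{prop:model}(ii), membership in $\Phi(\cW)$ is a condition on a bounded number of ranks of matrices of size $O(|\bn|)$, with entries affine-linear in $x$.
By Proposition~\ref{prop:model}(i), the numbers $\chi(A_l,E)$, and hence $v(E)$, are determined by a bounded number of ranks of differentials in the complexes $\Hom^\bullet(\Phi A_l,P_x)$.
Lemma~\ref{lem:rank} shows that the first factor has cost $O(|\bn|^2)$.
\end{proof}

\section{The area bound}\label{sec:area}

We keep the notation of Section~\ref{sec:semistable}.
For a stack $\mathfrak Y$ of finite type with affine stabilizers, let $\Pi(\mathfrak Y)\in\mathbb Q(t)$ be its virtual Poincar\'e function.
It is normalized so that $\Pi(\mathbb A^1)=\LL\coloneqq t^2$ and so that, for a variety, its value at $t=1$ is the Euler characteristic.
For a constructible function $\mu$, put $\Pi(\mathfrak Y,\mu)=\sum_jj\,\Pi(\mu^{-1}(j))$.

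Suppose that $Z_\sigma(\gamma)\in\mathbb R_{>0}e^{i\pi\phi}$.
Let $\fF_k$ be the stack of objects of $\fM_\sigma(\phi,\gamma)$ with a flag of length $k$ in $\cP_\sigma(\phi)$.
Let $\mu$ be either $1$ or the pullback of the Behrend function $\nu$ of $\fM_\sigma(\phi,\gamma)$, and define
\[
J_\sigma(\gamma,\mu)=\lim_{t\to1}\,(\LL-1)\sum_{k\geq1}\frac{(-1)^{k-1}}k\,\Pi(\fF_k,\mu).
\]
If $Z_\sigma(\gamma)=0$, put $J_\sigma(\gamma,\mu)=0$.
On a Calabi--Yau threefold, $\DT_\sigma(\gamma)=-J_\sigma(\gamma,\nu)$ by definition \cite{JS12}, \cite[Section~5]{PT19}.
The numbers $J_\sigma(\gamma,1)$ are Joyce's Euler characteristic invariants \cite{Joy}.

\begin{theorem}\label{thm:area}
Let $X$ be a smooth projective complex variety, and let $K\subset\Stab^\dagger(X)$ be compact.
There is a constant $C$ such that
\[
|J_\sigma(\gamma,\mu)|\leq\exp\bigl(C\,|Z_\sigma(\gamma)|^2\bigr)
\]
for all $\sigma\in K$, all nonzero $\gamma\in\Knum(X)$, and $\mu\in\{1,\nu\}$.
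\end{theorem}

The limit defining $J_\sigma(\gamma,\mu)$ involves cancellation between poles of high order, so it cannot be estimated term by term.
We first rewrite it as a sum of ordinary Euler integrals.

After a shift, we may assume that $\phi\in(0,1]$.
Choose a model as in Theorem~\ref{thm:tame}, and take $\cA=\cP_\sigma((0,1])$.
Let $U^\gamma_\bb\subset U_\bb$ be the locus where the diagonal blocks represent objects of $\cP_\sigma(\phi)$ whose classes add up to $\gamma$.
By \eqref{eq:linear} it is nonempty for only finitely many $\bb$.

We need to compare Behrend functions.
Let $\fM_\Lambda$ be the algebraic stack of objects of $\Db(\Lambda)$ without negative self-extensions \cite{TV07}.
By Proposition~\ref{prop:model}(i), $\Phi$ is bijective on $\Hom$, $\Ext^1$ and $\Ext^2$.
So $\fM_\sigma(\phi,\gamma)\to\fM_\Lambda$ is \'etale, injective on points and bijective on automorphisms, and hence is an open immersion.
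Let $U^\circ_\bn\subset U_\bn$ be the open subscheme of complexes lying in its image.
Every infinitesimal deformation of $P_x$ in the derived category comes from a deformation of $x$, so $U_\bn^\circ\to\fM_\sigma(\phi,\gamma)$ is smooth.
The tangent space of $U_\bn$ at $x$ is the space of cocycles in $\End^1(P_\bn)$.
As negative self-extensions vanish, the relative dimension is $\sum_{p\geq0}(-1)^p\dim\End^{-p}(P_\bn)$, which does not depend on $x$.
Therefore
\begin{equation}\label{eq:sign}
\nu(P_x)=\pm\,\nu_{U_\bn}(x)\qquad\text{for }x\in U_\bn^\circ,
\end{equation}
with a sign depending only on $\bn$.

\begin{proposition}\label{prop:formula}
For each type $\bb=(\bn_1,\dots,\bn_k)$, with sum $\bn$, there are at most $|\bn|!$ subsets $\Sigma_{\bb,\lambda}\subset\End^1(P_\bn)\times\CC^b$, where $b=b(\bb,\lambda)\leq C_\Lambda|\bn|^2$, whose indicator functions have cost at most $C_\Lambda|\bn|^2$, such that
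\[
J_\sigma(\gamma,\mu)=\sum_\bb\frac{(-1)^{k-1}}{k\cdot\bn!}\sum_\lambda\int\one_{\Sigma_{\bb,\lambda}}(y,z)\,\one_{U^\gamma_\bb}(y)\,\mu(P_y)\,d\chi.
\]
\end{proposition}

\begin{proof}
Let $\fF_\bb\subset\fF_k$ be the constructible locus of flags of type $\bb$.
Then
\begin{equation}\label{eq:stack}
\Pi(\fF_\bb,\mu)=\LL^{e(\bb)}\,\Pi(U^\gamma_\bb,\mu)/\Pi(G_\bb).
\end{equation}
To see this, stratify $\fF_\bb$ by quotients $[\mathsf Z/\GL_N]$ on which $\mu$ is constant, and form the fiber product of $\mathsf Z$ and $U_\bb^\gamma$ over $\fF_\bb$.
It is a $\GL_N$-torsor over the corresponding part of $U^\gamma_\bb$.
The proof of Lemma~\ref{lem:flags} works over any extension field of $\CC$.
So the fiber over the generic point of any subvariety of $\mathsf Z$ is the quotient of $G_\bb$ by a unipotent group of dimension $e(\bb)$.
Computing $\Pi$ of the fiber product in these two ways gives \eqref{eq:stack}.

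We now put all the terms with the same sum $\bn$ over a common denominator.
Let $V=\bigoplus\CC^{n_{ij}}$ and $\GL_\bn=\prod\GL_{n_{ij}}$.
Let $\operatorname{rad}\subset\End^0(P_\bn)$ be the space of maps without scalar components, and put
\[
H^+=\bigoplus_{p\geq1\text{ odd}}\End^{-p}(P_\bn),\qquad H^-=\operatorname{rad}\oplus\bigoplus_{p\geq2\text{ even}}\End^{-p}(P_\bn).
\]
As representations of $\GL_\bn$, the spaces $\End^1(P_\bn)$, $H^+$ and $(H^-)^\vee$ are sums of spaces $\Hom(\CC^{n_{ij}},\CC^{n_{i'j'}})$.
We view their elements as tuples of endomorphisms of $V$.
The type $\bb$ determines a standard flag of graded subspaces of $V$, with stabilizer $Q\subset\GL_\bn$, and $G_\bb=Q\ltimes(1+F^0\operatorname{rad})$.
Put
\[
H_\bb=F^0H^+\oplus(F^0H^-)^\perp\subset H^+\oplus(H^-)^\vee,\qquad\widehat U_\bb=\GL_\bn\times^Q(U^\gamma_\bb\times H_\bb).
\]
Since $\dim H_\bb=e(\bb)-\dim F^0\operatorname{rad}+\dim H^-$, equation \eqref{eq:stack} becomes
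\begin{equation}\label{eq:common}
\Pi(\fF_\bb,\mu)=\LL^{-\dim H^-}\,\Pi(\widehat U_\bb,\mu)/\Pi(\GL_\bn).
\end{equation}

Fix $\bn$, and let $\widehat U_k$ be the disjoint union of the $\widehat U_\bb$ of length $k$ and sum $\bn$.
A point of $\widehat U_k$ is a tuple $(V_\bullet,x,z^+,z^-)$ with the following properties.
\begin{itemize}
\item $V_\bullet$ is a strictly increasing flag of graded subspaces of $V$, of length $k$.
\item $x\in U_\bn^\circ$ preserves $V_\bullet$, and its graded pieces are minimal and lie in $\cP_\sigma(\phi)$.
\item $z^+\in H^+$ preserves $V_\bullet$, and $z^-\in(H^-)^\vee$ maps each $V_l$ into $V_{l-1}$.
\end{itemize}
Let $T\subset\GL_\bn$ be the diagonal torus.
The stabilizer in $T$ of such a tuple is the unit group of a subalgebra of the diagonal matrices.
It is therefore the subtorus $T_\pi$ attached to a partition $\pi$ of the basis of $V$.

Suppose that $\pi$ has blocks $V^1,\dots,V^c$ with $c\geq2$.
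A tuple is fixed by $T_\pi$ exactly when $x$, $z^+$, $z^-$ and $V_\bullet$ are direct sums over the blocks.
Deleting repetitions from the induced filtration of $V^a$ gives a flag of some length $k_a\geq1$.
The three properties above depend only on these reduced flags, because minimality and membership in $\cP_\sigma(\phi)$ are preserved by direct sums and summands.
Hence the part of $\widehat U_k^{T_\pi}$ with given $(k_a)$ is a disjoint union of copies of a variety independent of $k$, compatibly with $\mu$.
The number of copies is the coefficient of $\prod_a\xi_a^{k_a}$ in $(\prod_a(1+\xi_a)-1)^k$.
But
\[
\sum_{k\geq1}\frac{(-1)^{k-1}}k\Bigl(\prod_a(1+\xi_a)-1\Bigr)^k=\sum_a\log(1+\xi_a)
\]
contains no mixed monomials.
Thus $\sum_k\frac{(-1)^{k-1}}k\Pi(\widehat U_k^{T_\pi},\mu)=0$.
By inclusion-exclusion over partitions, in the sum $\sum_k\frac{(-1)^{k-1}}k\Pi(\widehat U_k,\mu)$ we may replace $\widehat U_k$ by the locus $\widehat U_k^{\mathrm{free}}$ where $T/\CC^*$ acts freely.

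The flag variety $\GL_\bn/Q$ has at most $|\bn|!$ Schubert cells $\mathsf A_\lambda$.
After permuting the basis, the part of $\widehat U_\bb$ over $\mathsf A_\lambda$ is $T$-equivariantly isomorphic to $U^\gamma_\bb\times H_\bb\times\mathsf A_\lambda$, and $\mu$ is pulled back from the first factor.
This set lies in the vector space $\End^1(P_\bn)\times H_\bb\times\mathsf A_\lambda$, of dimension $O(|\bn|^2)$, on which the weights of $T$ have the form $e_\alpha-e_\beta$.
Identify $T/\CC^*$ with the subtorus where one coordinate equals $1$, and let $\Sigma_{\bb,\lambda}$ be the slice given by Lemma~\ref{lem:slice}.
Then
\[
\Pi(\widehat U_\bb^{\mathrm{free}},\mu)=(\LL-1)^{|\bn|-1}\sum_\lambda\Pi\bigl(\Sigma_{\bb,\lambda}\cap(U_\bb^\gamma\times H_\bb\times\mathsf A_\lambda),\mu\bigr).
\]
Since $\Pi(\GL_\bn)/(\LL-1)^{|\bn|}\to\bn!$ as $t\to1$, substituting in \eqref{eq:common} proves the formula.
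\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Put $m=|Z_\sigma(\gamma)|$.
All implied constants below depend only on $X$ and $K$.
We may assume that a semistable object of class $\gamma$ exists.
Then $m$ is bounded below by a positive constant, by \eqref{eq:linear}.

The factors of a flag in $\cP_\sigma(\phi)$ have classes $\gamma_i$ with $\sum_i|Z_\sigma(\gamma_i)|=m$.
By \eqref{eq:linear}, their types and classes satisfy
\begin{equation}\label{eq:total}
\sum_i\bigl(|\bn_i|+\|\gamma_i\|\bigr)=O(m).
\end{equation}
By \eqref{eq:count}, only $e^{O(m)}$ types $\bb$ and sequences $(\gamma_i)$ occur.
So the formula of Proposition~\ref{prop:formula} has $e^{O(m^2)}$ nonzero terms, with coefficients at most $1$ in absolute value.

Fix one term.
Let $L\subset\End^1(P_\bn)$ be the linear space of filtered maps with minimal diagonal blocks.
Then
\[
\one_{U_\bb^\gamma}(y)=\one_{y\in L,\ y^2=0}\sum_{\gamma_1+\dots+\gamma_k=\gamma}\ \prod_i\delta^\sigma_{\phi,\gamma_i}(P_{y_i}).
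\]
By Theorem~\ref{thm:tame}, each product has cost at most $C\sum_i(|\bn_i|+\|\gamma_i\|)^2$, which is $O(m^2)$ by \eqref{eq:total}.
Hence $\one_{U^\gamma_\bb}$ has cost $O(m^2)$.
Multiplying by $\one_{\Sigma_{\bb,\lambda}}$ and integrating out $z$ gives a function $f$ of cost $O(m^2)$ on $\End^1(P_\bn)$, supported on $U_\bn^\circ$.
By \eqref{eq:sign}, our integral is $\int_{U_\bn}f\,d\chi$ if $\mu=1$, and is $\pm\int_{U_\bn}f\,\nu_{U_\bn}\,d\chi$ if $\mu=\nu$.
The scheme $U_\bn$ is defined by $O(m^2)$ quadrics in $O(m^2)$ variables.
Corollary~\ref{cor:integral} therefore bounds the integral by $e^{O(m^2)}$.
\end{proof}

\begin{corollary}\label{cor:gauss}
Let $X$ be a smooth projective Calabi--Yau threefold, and let $K\subset\Stab^\dagger(X)$ be compact.
For $s\gg0$, the series $\sum_{\gamma\neq0}|\Omega_\sigma(\gamma)|\,e^{-s|Z_\sigma(\gamma)|^2}$ converges uniformly for $\sigma\in K$.
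\end{corollary}

\begin{proof}
M\"obius inversion and Theorem~\ref{thm:area} give $|\Omega_\sigma(\gamma)|\leq2\exp(C|Z_\sigma(\gamma)|^2)$.
If $\Omega_\sigma(\gamma)\neq0$, then $\gamma$ is a multiple of the class of a semistable object, so $\|\gamma\|\leq C'|Z_\sigma(\gamma)|$ by \eqref{eq:linear}.
For $s>C$, the series is thus dominated by $2\sum_\gamma\exp(-(s-C)\|\gamma\|^2/C'^2)$.
\end{proof}

\begin{remark}
The invariants are preserved by derived equivalences.
So Theorem~\ref{thm:area} also holds on the image of $\Stab^\dagger(X')$ under any equivalence $\Db(X')\simeq\Db(X)$ with $X'$ smooth and projective.
We make no claim about other components: besides the mass-Hom bound, the proof of Theorem~\ref{thm:tame} needs one tame stability condition to start from.
\end{remark}

\end{document}
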